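\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bbP}{\mathbb P}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Degrees of irrationality]{Degrees of irrationality of rationally
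connected varieties and a fibration theorem for uniruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic zero and let $X$ be a rationally
connected $k$-variety of dimension $n$. We show that $X$ admits a dominant
rational map to $\bbP^n$, defined over $k$, of degree at most $(n(n+1))^n$.
The existence of some bound depending only on $n$ follows from Birkar's
boundedness theorem, which does not supply an explicit value. Our proof uses
neither that theorem nor the minimal model program.

As applications, we bound the degrees of closed points on rationally
connected varieties and obtain a quantitative substitute for L\"uroth's
theorem in every dimension. We also show that no bound valid over all fields
of characteristic zero can be smaller than $6^{[n/2]}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

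Let $k$ be a field of characteristic zero, not necessarily algebraically
closed, and let $X$ be a geometrically integral $k$-variety of dimension $n$.
The {\em degree of irrationality} $\irr_k(X)$ is the least degree of a
dominant rational map
\begin{equation} \label{e.map}
X \dra \bbP^n
\end{equation}
defined over $k$. In other words, it is the least value of
$[k(X):k(t_1,\dots,t_n)]$, as $t_1,\dots,t_n$ ranges over the transcendence
bases of $k(X)$. This invariant goes back to Moh and Heinzer~\cite{mh}; for
later developments see~\cite{bdelu}. It equals $1$ exactly when $X$ is
rational over $k$. The fibers of \eqref{e.map} show that it also bounds the
least degree of a closed point of $X$.

We shall be concerned with the following problem: {\em how large can
$\irr_k(X)$ be if $X$ is rationally connected?} Denote by $\iota(n)$ the
supremum of $\irr_k(X)$, taken over all fields $k$ of characteristic zero and
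all rationally connected $k$-varieties $X$ of dimension $n$. Denote by
$\delta(n)$ the supremum of the least degree of a closed point, taken over
the same $k$ and $X$. Then $\delta(n) \leq \iota(n)$, and
$\delta(1)=\iota(1)=2$. Chen and Stapleton~\cite{cs} showed that already over
$\bbC$ there are Fano hypersurfaces whose degree of irrationality is at least
of order $\sqrt n$.

Two methods have been available in the opposite direction. The first is the
Riemann--Roch theorem. If $X$ is smooth, projective and rationally connected
then $\chi(\cO_X)=1$, so the greatest common divisor of the degrees of the
closed points of $X$ divides $\prod_p p^{[n/(p-1)]}$; cf.~\cite{elw}. This
does not bound the degree of any one point. Indeed, a rationally connected
surface may have points of coprime degrees and no rational point~\cite{ctc}.
The second method is the one used by Prokhorov and Shramov~\cite{ps} in their
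work on the Jordan property. The minimal model program~\cite{bchm} breaks $X$
up into terminal Fano varieties, and these are bounded by a theorem of
Birkar~\cite{birkar}. It follows that $\iota(n)$ is finite. As far as we
know, this argument has not produced an explicit bound for $\iota(n)$ or
$\delta(n)$ valid for all $n$. Moreover, the constants that enter it are very
large: there are terminal Fano $n$-folds whose first non-zero anti-plurigenus
occurs in a degree which is doubly exponential in $n$~\cite{etw}.

We replace the minimal model program by the following fibration theorem.

\begin{thm} \label{thm.A} {\rm (Theorem~\ref{thm.uniruled})}
Let $X$ be a uniruled $k$-variety of dimension $n$. Then there are an integer
$1 \leq f \leq n$, a $k$-variety $B$ of dimension $n-f$ and a dominant
rational map $X \dra B \times \bbP^f$, defined over $k$, of degree at most
$(f(n+1))^f$.
\end{thm}

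Induction on the dimension then gives our main result.

\begin{thm} \label{thm.B} {\rm (Theorem~\ref{thm.main})}
Let $X$ be a rationally connected $k$-variety of dimension $n$. Then
\[ \irr_k(X) \leq N(n) := (n(n+1))^n \, . \]
\end{thm}

The idea of the proof is to minimize something other than the degree of
\eqref{e.map}. We fix a free rational curve on $X$ and choose a generically
finite linear system $L$ whose degree on this curve is as small as possible.
The adjoint system $K+L$ has smaller degree, so it is not generically finite.
This forces the Seshadri constants of $L$ to be at most $n+1$; see
Section~\ref{sect3}. The curves responsible for these Seshadri constants
sweep out the fibers of a rational map which is defined over $k$, and $L$ has
small degree on these fibers; see Sections~\ref{sect4} and~\ref{sect5}.

The first step combines the classical termination of adjunction of
Castelnuovo and Enriques with a criterion of Demailly~\cite{demailly}. The
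second rests on the differentiation argument of Ein, K\"uchle and
Lazarsfeld~\cite{ekl}. Over $\bbC$, the principle that small Seshadri
constants give rise to fibrations is due to Nakamaye~\cite{nakamaye} and to
Hwang and Keum~\cite{hk}; see also Ambro and Ito~\cite{ai}. We give a
complete proof of the version we need, where the ground field is arbitrary
and the degree of the fibers is bounded explicitly.

In Section~\ref{sect7} we draw the following consequences.

\begin{thm} \label{thm.C}
\begin{enumerate}
\item {\rm (Corollary~\ref{cor.points})} On a rationally connected
$k$-variety of dimension $n$, the closed points of degree $\leq N(n)$ are
Zariski dense.

\item {\rm (Corollary~\ref{cor.fibration})} A fibration with rationally
connected generic fiber of dimension $r$, over a base of any dimension, has a
rational multisection of degree $\leq N(r)$.

\item {\rm (Corollary~\ref{cor.luroth})} Every field
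$k \subset E \subset k(x_1,\dots,x_m)$ of transcendence degree $n$ over $k$
has degree $\leq N(n)$ over a purely transcendental extension of $k$.
\end{enumerate}
\end{thm}

The final section is devoted to lower bounds, which we obtain from fixed
points of abelian groups. Together with Theorem~\ref{thm.B}, they show that
the growth of $\iota(n)$ and $\delta(n)$ is singly exponential.

\begin{thm} \label{thm.D} {\rm (Theorem~\ref{thm.growth})}
For every $n \geq 1$,
\[ 6^{[n/2]} \leq \delta(n) \leq \iota(n) \leq (n(n+1))^n \, . \]
In particular, both $\delta(n)$ and $\iota(n)$ are of the form
$\exp(n^{1+o(1)})$.
\end{thm}

Note that the logarithms of the two bounds differ by a factor of order
$\log n$; we have not been able to close this gap. Note also that the
examples behind the lower bound are defined over function fields, so they say
nothing about degrees of irrationality over $\bbC$.

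The characteristic of $k$ enters through resolution of singularities, the
existence of free rational curves, the Kawamata--Viehweg vanishing theorem
and Lemma~\ref{lem.diff}. We make no claims in positive characteristic.

\section{Notation and terminology}
\label{sect2}

We collect here the symbols that appear most often.
\[
\begin{array}{lcl}
k & & \mbox{a field of characteristic $0$} \\
\Omega & & \mbox{a universal domain over $k$; see \S\ref{ss.generic}} \\
k_V & & \mbox{the field of definition of $V$; see \S\ref{ss.generic}} \\
K_X & & \mbox{a canonical divisor of a smooth variety $X$} \\
\ord_x(s) & & \mbox{the order of vanishing of a section $s$ at a smooth point $x$} \\
\mult_x(C) & & \mbox{the multiplicity of a curve $C$ at $x$} \\
N(n) & & \mbox{$(n(n+1))^n$, with $N(0)=1$}
\end{array}
\]

\subsection{Varieties} \label{ss.var}
A $k$-variety is a geometrically integral separated scheme of finite type
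over $k$. Its function field is a finitely generated regular extension of
$k$. The same is true of every intermediate field $k \subset F \subset k(X)$,
so $F$ is the function field of a $k$-variety. Divisors, line bundles and
maps are defined over $k$ unless we say otherwise. Curves are reduced and
irreducible.

\subsection{Generic points} \label{ss.generic}
It will be convenient to use the language of generic points; the facts
recalled here can be found in~\cite[Chapters II and III]{lang}. We fix an
algebraically closed field $\Omega$ of infinite transcendence degree over
$k$. A subfield of $\Omega$ will be called {\em small} if it is a finitely
generated extension of $k$. If $F$ is small then the fixed field of
$\Aut(\Omega/F)$ is $F$.

Let $X$ be a projective $k$-variety. We identify closed subsets of $X_\Omega$
with their sets of $\Omega$-points; the group $\Aut(\Omega/k)$ permutes them.
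An irreducible closed subset $V \subset X_\Omega$ has a smallest field of
definition $k_V \supset k$. This field is small, and
$\sigma \in \Aut(\Omega/k)$ satisfies $\sigma(V)=V$ if and only if $\sigma$
is the identity on $k_V$.

Let $F \supset k_V$ be a small field. A point $y \in V$ is {\em generic on
$V$ over $F$} if it lies in no proper closed subset of $V$ defined over $F$.
Such points exist, and any two of them are conjugate under $\Aut(\Omega/F)$.
The set $V$ descends to an $F$-variety, whose function field is isomorphic to
$F(y)$ over $F$. By a {\em generic point of $X$} we shall mean a point which
is generic on $X_\Omega$ over $k$. Such a point is smooth.

If $V$ contains a generic point of $X$ then every point $y$ which is generic
on $V$ over $k_V$ is itself a generic point of $X$. Indeed, a closed subset
defined over $k$ that contains $y$ contains all of $V$.

\subsection{Rational curves} \label{ss.rc}
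We call a $k$-variety {\em uniruled} or {\em rationally connected} if a
smooth projective model of it has this property over an algebraic closure
$\overline k$. We shall use the following standard facts;
see~\cite[II.3, IV.1.9 and IV.3]{kollar}.

\smallskip
(i) A rationally connected variety of positive dimension is uniruled.

\smallskip
(ii) If $X$ is rationally connected and $X \dra B$ is dominant then $B$ is
rationally connected.

\smallskip
(iii) A smooth projective uniruled variety $X$ carries a free rational curve
$\gamma \colon \bbP^1 \to X_{\overline k}$. It satisfies
$K_X \cdot \gamma \leq -2$. Since its deformations cover a dense subset of
$X_{\overline k}$, we have $D \cdot \gamma \geq 0$ for every effective
divisor $D$.

\subsection{Linear projections} \label{ss.proj}
Let $V$ be a projective variety of dimension $f$ over a field $F$ of
characteristic zero, and let $L$ be a globally generated line bundle on $V$
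such that $(L^f)>0$. Then
\begin{equation} \label{e.proj}
\irr_F(V) \leq (L^f) \, .
\end{equation}
Indeed, the sections of $L$ map $V$ onto an $f$-dimensional subvariety $W$ of
a projective space, and $(L^f)=\deg(V/W) \cdot \deg(W)$. Since $F$ is
infinite, there is a finite linear projection $W \to \bbP^f$ defined over
$F$, and its degree is $\deg(W)$.

\section{Linear systems of minimal degree}
\label{sect3}

\begin{defn} \label{def.curve}
Let $L$ be a line bundle on a projective $k$-variety $X$, let
$x \in X(\Omega)$ and let $\alpha>0$ be a real number. An {\em $\alpha$-curve
at $x$} is a curve $C \subset X_\Omega$ passing through $x$ such that
\[ (L \cdot C) \leq \alpha \mult_x(C) \, . \]
\end{defn}

This condition depends only on $C$, $x$ and the restriction of $L$ to $C$.
An automorphism $\sigma \in \Aut(\Omega/k)$ takes $\alpha$-curves at $x$ to
$\alpha$-curves at $\sigma(x)$. If $L$ is nef, the infimum of those $\alpha$
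for which there is an $\alpha$-curve at $x$ is the Seshadri constant of $L$
at $x$.

The purpose of this section is to show that a uniruled variety has a
generically finite linear system with small Seshadri constants.

\begin{thm} \label{thm.minimal}
Let $X$ be a uniruled $k$-variety of dimension $n$. Then there are a smooth
projective $k$-variety $X'$, birational to $X$, and a line bundle $L$ on $X'$
such that

\smallskip
{\rm (a)} $L$ is globally generated and $(L^n)>0$, and

\smallskip
{\rm (b)} for every $\alpha>n+1$ and every $x \in X'(\Omega)$ there is an
$\alpha$-curve at $x$.
\end{thm}

We shall say that a divisor $D$ on a smooth projective variety of dimension
$n$ is {\em generically finite} if $|D| \neq \emptyset$ and the image of the
rational map given by $|D|$ has dimension $n$. This property is not affected
by extending the ground field. The following lemma is a special case of
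Demailly's criterion; see~\cite{demailly} or~\cite[Section 5.1]{laz}.

\begin{lem} \label{lem.demailly}
Let $L$ be a nef and big divisor on a smooth projective $k$-variety $X$ of
dimension $n \geq 1$. Suppose that for some $\alpha>n+1$ and some
$x \in X(\Omega)$ there is no $\alpha$-curve at $x$. Then $K_X+L$ is
generically finite.
\end{lem}

\begin{proof}
Let $\nu \colon Y \to X_\Omega$ be the blowup of $x$ and let
$E=\nu^{-1}(x)$. The divisor $\nu^*L-\alpha E$ is nef. Indeed, it has
positive degree on the curves in $E$. Its degree on the strict transform of a
curve $C \subset X_\Omega$ is $(L \cdot C)-\alpha \mult_x(C) \geq 0$, where
$\mult_x(C)=0$ if $x \notin C$. Hence
\[ M := \nu^*L-(n+1)E = \frac{n+1}{\alpha}\,(\nu^*L-\alpha E)
 + \Bigl(1-\frac{n+1}{\alpha}\Bigr)\nu^*L \]
is nef and big. Since $K_Y+M=\nu^*(K_X+L)-2E$, the Kawamata--Viehweg
vanishing theorem gives $H^1(Y,\nu^*(K_X+L)-2E)=0$. Since
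$\nu_*\cO_Y(-2E)=\fm_x^2$, the Leray spectral sequence shows that
\[ H^1(X_\Omega, \cO(K_X+L) \otimes \fm_x^2)=0 \, . \]
Thus the sections of $K_X+L$ map onto $\cO(K_X+L) \otimes \cO/\fm_x^2$. The
rational map they define is therefore regular and unramified at $x$, and its
image has dimension $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.minimal}]
We may assume that $X$ is smooth and projective. Fix a free rational curve
$\gamma$ as in \S\ref{ss.rc}(iii); it need not be defined over $k$. If $D$ is
a generically finite divisor on $X$ then $D \cdot \gamma$ is a non-negative
integer. Among all generically finite divisors defined over $k$, choose $D$
so that $D \cdot \gamma$ is minimal.

Let $\mu \colon X' \to X$ be a resolution of the base ideal of $|D|$, with
$X'$ smooth and projective over $k$. Write
\[ \mu^*D=L+E \, , \]
where $E$ is the fixed divisor of $\mu^*|D|$. Then $L$ is globally generated
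and defines the same rational map as $D$. Hence $(L^n)>0$, which proves (a).

We claim that $K_{X'}+L$ is not generically finite. Assume that it is, and
consider the divisor
\[ D' := \mu_*(K_{X'}+L)=K_X+D-\mu_*E \]
on $X$, which is defined over $k$. If $h \in k(X)^*$ satisfies
$\divi(h)+K_{X'}+L \geq 0$ on $X'$ then, pushing forward, we find that
$\divi(h)+D' \geq 0$ on $X$. Thus $H^0(X',K_{X'}+L) \subset H^0(X,D')$, as
subspaces of $k(X)$, and $D'$ is generically finite. On the other hand,
$\mu_*E$ is effective, so that
\[ D' \cdot \gamma = K_X \cdot \gamma + D \cdot \gamma - \mu_*E \cdot \gamma
 \leq D \cdot \gamma - 2 \, . \]
This contradicts the choice of $D$ and proves the claim. Part (b) now follows
from Lemma~\ref{lem.demailly}.
\end{proof}

\section{Base loci at generic points}
\label{sect4}

In this section and the next, $X$ is a projective $k$-variety of dimension
$n \geq 1$, possibly singular, and $L$ is a nef line bundle on $X$.

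\subsection*{Differentiating sections}

The following lemma is a form of~\cite[Proposition 2.3]{ekl}.

\begin{lem} \label{lem.diff}
Let $x$ and $y$ be generic points of $X$, let $m \geq 1$ be an integer and
let $a \geq 0$ be a real number. Suppose that every
$s \in H^0(X_\Omega,L^{m})$ with $\ord_x(s)>a$ vanishes at $y$. Then
\[ \ord_y(s) \geq \ord_x(s)-a \]
for every non-zero $s \in H^0(X_\Omega,L^{m})$.
\end{lem}

Note that $x$ and $y$ are not assumed to be independent over $k$.

\begin{proof}
Choose a smooth dense affine open subset $U=\Spec(A)$ of $X$, a
trivialization of $L$ on $U$, and functions $t_1,\dots,t_n \in A$ whose
differentials form a basis of the cotangent bundle of $U$, all defined over
$k$. Being generic, $x$ and $y$ lie in $U(\Omega)$. Let $\fm_x$ and $\fm_y$
be the corresponding maximal ideals of $A \otimes_k \Omega$. We view
\[ H^0(X_\Omega,L^m)=H^0(X,L^m) \otimes_k \Omega \]
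as a subspace of $A \otimes_k \Omega$. A $k$-derivation $\partial$ of
$\Omega$ extends to the derivation $1 \otimes \partial$ of
$A \otimes_k \Omega$, which preserves this subspace. We shall again denote it
by $\partial$. By the Leibniz rule, $\partial(I^{r}) \subset I^{r-1}$ for
every ideal $I$ and every $r \geq 1$. In particular,
\begin{equation} \label{e.drop}
\ord_x(\partial s) \geq \ord_x(s)-1 \, .
\end{equation}

We claim that if $s \neq 0$ and $\ord_y(s)=r \geq 1$ then there is a
$\partial$ such that $\ord_y(\partial s)=r-1$. The functions
$u_i=t_i-t_i(y)$ are local parameters at $y$. Hence
\[ s \equiv P(u_1,\dots,u_n) \pmod{\fm_y^{r+1}} \]
for a non-zero form $P$ of degree $r$ with coefficients in $\Omega$. Since
the characteristic is zero, $\partial P/\partial u_j \neq 0$ for some $j$.
Since $y$ is generic, the elements $t_1(y),\dots,t_n(y)$ of $\Omega$ are
algebraically independent over $k$. Thus there is a $k$-derivation $\partial$
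of $\Omega$ with $\partial(t_j(y))=-1$ and $\partial(t_i(y))=0$ for
$i \neq j$. Then $\partial u_j=1$ and $\partial u_i=0$ for $i \neq j$. The
terms obtained by differentiating the coefficients of $P$ lie in $\fm_y^r$,
so that
\[ \partial s \equiv \frac{\partial P}{\partial u_j}(u_1,\dots,u_n)
 \pmod{\fm_y^{r}} \, . \]
This proves the claim.

Now let $s \neq 0$ be arbitrary and set $r=\ord_y(s)$. Applying the claim $r$
times, we obtain a section $s'$ of $L^m$ which does not vanish at $y$. By our
assumption $\ord_x(s') \leq a$, and by \eqref{e.drop}
$\ord_x(s') \geq \ord_x(s)-r$. The lemma follows.
\end{proof}

\subsection*{A triangle inequality}

\begin{defn} \label{def.B}
Let $x$ be a generic point of $X$ and let $w>0$ be a real number. We denote
by $B_w(x) \subset X_\Omega$ the set of common zeros of all sections
$s \in H^0(X_\Omega,L^m)$, for all $m \geq 1$, such that $\ord_x(s)>wm$.
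\end{defn}

The set $B_w(x)$ is closed, contains $x$, and increases with $w$. Loci of
this kind are studied in~\cite{ai}.

\begin{prop} \label{prop.B}
Let $x$ be a generic point of $X$.

\smallskip
{\rm (a)} Every $\alpha$-curve at $x$ is contained in $B_\alpha(x)$.

\smallskip
{\rm (b)} If $w^n<(L^n)$ then $B_w(x) \neq X_\Omega$.

\smallskip
{\rm (c)} If $y \in B_w(x)$ is a generic point of $X$ then
$B_{w'}(y) \subset B_{w+w'}(x)$ for every $w'>0$.
\end{prop}

\begin{proof}
(a) Let $C$ be an $\alpha$-curve at $x$ and let $s$ be a section of $L^m$
with $\ord_x(s)>\alpha m$. If $s$ did not vanish on $C$, we would have
\[ m (L \cdot C) \geq \ord_x(s) \mult_x(C) > \alpha m \mult_x(C)
 \geq m (L \cdot C) \, . \]

(b) Since $L$ is nef, $\dim H^0(X_\Omega,L^m)=(L^n)\,m^n/n!+O(m^{n-1})$;
see~\cite[Corollary 1.4.41]{laz}. The requirement $\ord_x(s)>wm$ amounts to
\[ \binom{[wm]+n}{n}=\frac{w^nm^n}{n!}+O(m^{n-1}) \]
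linear conditions on $s$. For large $m$ they have a non-zero solution.

\smallskip
(c) Let $s$ be a non-zero section of $L^m$ with $\ord_x(s)>(w+w')m$. Since
$y \in B_w(x)$, Lemma~\ref{lem.diff} applies with $a=wm$ and gives
$\ord_y(s)>w'm$. Thus $s$ vanishes on $B_{w'}(y)$.
\end{proof}

\section{Saturated subvarieties}
\label{sect5}

We keep the notation of Section~\ref{sect4}. In addition, we fix $\alpha>0$
and assume throughout this section that
\begin{equation} \label{e.assume}
\mbox{there is an $\alpha$-curve at a generic point of $X$.}
\end{equation}
Since the generic points of $X$ are conjugate under $\Aut(\Omega/k)$, there
is then an $\alpha$-curve at each of them.

\begin{defn} \label{def.sat}
An irreducible closed subset $V \subset X_\Omega$ is {\em saturated} if

\smallskip
(i) $V$ contains a generic point of $X$, and

\smallskip
(ii) for some point $y$ which is generic on $V$ over $k_V$, every
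$\alpha$-curve at $y$ is contained in $V$.
\end{defn}

By conjugation, (ii) then holds for {\em every} $y$ which is generic on $V$
over $k_V$. The group $\Aut(\Omega/k)$ permutes the saturated subsets, and
$X_\Omega$ itself is saturated. By \S\ref{ss.generic} the point $y$ in (ii)
is a generic point of $X$. Hence, by \eqref{e.assume}, every saturated subset
has positive dimension.

The next theorem says that a smallest saturated subset is the generic fiber
of a rational map defined over $k$, and that it has small degree. This map
plays the role of the quotient of $X$ by chains of curves
in~\cite{campana} and~\cite{kmm}.

\begin{thm} \label{thm.sat}
Let $V$ be a saturated subset of the least possible dimension $f$, and let
$y$ be generic on $V$ over $k_V$. Then

\smallskip
{\rm (a)} $k_V \subset k(y)$, and

\smallskip
{\rm (b)} $(L^f \cdot V) \leq (f\alpha)^f$.
\end{thm}

For part (b) we need a way of producing saturated subsets.

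\begin{lem} \label{lem.gap}
If $(L^n)>(n\alpha)^n$ then there is a saturated subset $W \neq X_\Omega$.
\end{lem}

\begin{proof}
Let $x$ be a generic point of $X$. For $j=1,\dots,n$, let $d_j$ be the
largest dimension of an irreducible component of $B_{j\alpha}(x)$ passing
through $x$. By \eqref{e.assume} and parts (a) and (b) of
Proposition~\ref{prop.B},
\[ 1 \leq d_1 \leq d_2 \leq \dots \leq d_n \leq n-1 \, . \]
Hence $n \geq 2$ and $d_j=d_{j+1}$ for some $j \leq n-1$. Let $W$ be a
component of $B_{j\alpha}(x)$ of dimension $d_j$ passing through $x$. Since
$d_{j+1}=d_j$, the set $W$ is also a component of $B_{(j+1)\alpha}(x)$.

We will show that $W$ is saturated. Condition (i) holds because $x \in W$.
To check (ii), choose a small field $F$ over which every component of
$B_{(j+1)\alpha}(x)$ is defined, and let $y$ be generic on $W$ over $F$. Then
$W$ is the only component of $B_{(j+1)\alpha}(x)$ containing $y$. Moreover,
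$y$ is generic on $W$ over $k_W$, and hence is a generic point of $X$. Let
$C$ be an $\alpha$-curve at $y$. Since $y \in B_{j\alpha}(x)$, parts (a) and
(c) of Proposition~\ref{prop.B} give
\[ C \subset B_\alpha(y) \subset B_{(j+1)\alpha}(x) \, . \]
As $C$ is irreducible and passes through $y$, we conclude that $C \subset W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.sat}]
(a) By \S\ref{ss.generic} it is enough to show that $\sigma(V)=V$ for every
$\sigma \in \Aut(\Omega/k(y))$. Set $V'=\sigma(V)$. Then $V'$ is a saturated
subset of dimension $f$, and $y=\sigma(y)$ is generic on $V'$ over
$k_{V'}=\sigma(k_V)$.

Let $W$ be an irreducible component of $V \cap V'$ containing $y$. Choose a
small field $F$ which contains $k_V$ and $k_{V'}$, and over which every
component of $V \cap V'$ is defined. Let $z$ be generic on $W$ over $F$. Then
$W$ is the only component of $V \cap V'$ containing $z$.

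We claim that $z$ is generic on $V$ over $k_V$. Indeed, let $Z \subset V$ be
a closed subset which is defined over $k_V$ and contains $z$. Then $Z \cap W$
is defined over $F$ and contains $z$, so $W \subset Z$. In particular,
$y \in Z$, and hence $Z=V$. This proves the claim. In the same way, $z$ is
generic on $V'$ over $k_{V'}$.

Since $V$ and $V'$ are saturated, every $\alpha$-curve at $z$ lies in
$V \cap V'$, and thus in $W$. As $W$ contains the generic point $y$ of $X$,
we see that $W$ is saturated. The minimality of $f$ now gives $W=V=V'$.

\smallskip
(b) Assume that $(L^f \cdot V)>(f\alpha)^f$. Let us view $V$ as a projective
variety over the field $k_V$, equipped with the nef line bundle $L|_V$. The
field $\Omega$ is a universal domain over $k_V$. Condition \eqref{e.assume}
holds for this variety, because there is an $\alpha$-curve at $y$ and it lies
in $V$. Thus Lemma~\ref{lem.gap} can be applied, with $X$ and $k$ replaced by
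$V$ and $k_V$. It gives an irreducible closed subset $W \subsetneq V$ and a
point $z$, generic on $W$ over the compositum $k_Vk_W$, such that

\smallskip
(1) $z$ is generic on $V$ over $k_V$, and

\smallskip
(2) every $\alpha$-curve at $z$ which lies in $V$, lies in $W$.

\smallskip
\noindent
Since $V$ is saturated, (1) implies that $z$ is a generic point of $X$ and
that every $\alpha$-curve at $z$ lies in $V$. Together with (2), this shows
that $W$ is a saturated subset of $X_\Omega$. This contradicts the minimality
of $f$.
\end{proof}

\begin{example}
Let $X=(\bbP^1)^n$, $L=\cO(1,\dots,1)$ and $\alpha=1$. The $n$ coordinate
lines through a point are $1$-curves at that point, so the only saturated
subset is $X_\Omega$. Here $(L^n)=n! \geq (n/e)^n$. Thus the bound of
Theorem~\ref{thm.sat}(b) cannot be improved by more than a factor of $e^f$.
\end{example}

\section{Upper bounds on the degree of irrationality}
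\label{sect6}

\subsection*{Uniruled varieties}

We now put Theorems~\ref{thm.minimal} and~\ref{thm.sat} together.

\begin{thm} \label{thm.uniruled}
Let $X$ be a uniruled $k$-variety of dimension $n$. Then there are an integer
$1 \leq f \leq n$, a $k$-variety $B$ of dimension $n-f$ and a dominant
rational map $X \dra B \times \bbP^f$, defined over $k$, of degree at most
$(f(n+1))^f$.
\end{thm}

\begin{proof}
After replacing $X$ by a birational model, we may assume that it is smooth
and projective and carries a line bundle $L$ as in
Theorem~\ref{thm.minimal}. Choose $\alpha>n+1$ so close to $n+1$ that
\[ (j\alpha)^j<(j(n+1))^j+1 \quad \mbox{for $j=1,\dots,n$.} \]
By Theorem~\ref{thm.minimal}(b), condition \eqref{e.assume} holds. Let $V$,
$f$ and $y$ be as in Theorem~\ref{thm.sat}, and set $F=k_V$. Recall that
$f \geq 1$. Since $(L^f \cdot V)$ is an integer, Theorem~\ref{thm.sat}(b)
gives
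\[ (L^f \cdot V) \leq (f(n+1))^f \, . \]

The morphism defined by $L$ is quasi-finite on a dense open subset of $X$
defined over $k$. This subset contains the generic point $y$ and hence meets
$V$. Thus the image of $V$ has dimension $f$, that is, $(L^f \cdot V)>0$.
Viewing $V$ as an $F$-variety and applying \eqref{e.proj}, we obtain a
transcendence basis $t_1,\dots,t_f$ of $F(y)$ over $F$ such that
\[ [F(y):F(t_1,\dots,t_f)] \leq (f(n+1))^f \, . \]
By Theorem~\ref{thm.sat}(a), $F(y)=k(y)$. Since $y$ is a generic point of
$X$, the field $k(y)$ is isomorphic to $k(X)$ over $k$. By \S\ref{ss.var},
$F=k(B)$ for a $k$-variety $B$, necessarily of dimension $n-f$. The inclusion
$F(t_1,\dots,t_f) \subset k(X)$ defines the required map.
\end{proof}

\subsection*{Rationally connected varieties}

\begin{thm} \label{thm.main}
Let $X$ be a rationally connected $k$-variety of dimension $n$. Then
$\irr_k(X) \leq N(n)$.
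\end{thm}

\begin{proof}
We argue by induction on $n$. If $n=0$ then $X=\Spec(k)$ and there is nothing
to prove. If $n \geq 1$ then $X$ is uniruled. Let $X \dra B \times \bbP^f$ be
as in Theorem~\ref{thm.uniruled}. By \S\ref{ss.rc}(ii), $B$ is rationally
connected, so there is a dominant map $B \dra \bbP^{n-f}$ of degree at most
$N(n-f)$. The composition
\[ X \dra B \times \bbP^f \dra \bbP^{n-f} \times \bbP^f \]
has degree at most
\[ (f(n+1))^f \cdot N(n-f) \leq (n(n+1))^f \cdot (n(n+1))^{n-f}=N(n) \, . \]
Since $\bbP^{n-f} \times \bbP^f$ is rational over $k$, this completes the
proof.
\end{proof}

\begin{remark}
Fano varieties with klt singularities are rationally connected~\cite{zhang}.
Thus Theorem~\ref{thm.main} applies to them, although they do not form a
bounded family in any dimension $\geq 2$.
\end{remark}

\section{Applications}
\label{sect7}

\subsection*{Closed points}

\begin{cor} \label{cor.points}
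Let $X$ be a $k$-variety of dimension $n$. Then the closed points of degree
$\leq \irr_k(X)$ are Zariski dense in $X$. In particular, if $X$ is
rationally connected then the closed points of degree $\leq N(n)$ are Zariski
dense.
\end{cor}

\begin{proof}
Let $\psi \colon X \dra \bbP^n$ be a dominant map of degree $d=\irr_k(X)$ and
let $U \subset X$ be a dense open subset. After shrinking $U$, we may assume
that $\psi$ is a finite flat morphism of degree $d$ from $U$ onto an open
subset $U'$ of $\bbP^n$. Since $k$ is infinite, $U'$ has a $k$-point. The
fiber over it consists of closed points of degree $\leq d$. The second
assertion follows from Theorem~\ref{thm.main}.
\end{proof}

\subsection*{Multisections}

Over an algebraically closed field, a proper rationally connected fibration
over a curve has a section~\cite{ghs}. This fails over bases of higher
dimension, but there is always a multisection whose degree is bounded
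independently of the base.

\begin{cor} \label{cor.fibration}
Let $\pi \colon X \to B$ be a dominant morphism of $k$-varieties whose
generic fiber is a rationally connected variety of dimension $r$. Then

\smallskip
{\rm (a)} there is a dominant rational map $X \dra B \times \bbP^r$ over $B$
of degree $\leq N(r)$,

\smallskip
{\rm (b)} there is an integral closed subscheme $Z \subset X$ such that
$\pi|_Z$ is dominant and generically finite of degree $\leq N(r)$, and

\smallskip
{\rm (c)} $\irr_k(X) \leq N(r) \irr_k(B)$.
\end{cor}

\begin{proof}
For (a) and (b), apply Theorem~\ref{thm.main} and Corollary~\ref{cor.points}
to the generic fiber of $\pi$, over the field $k(B)$. Part (c) follows
from~(a).
\end{proof}

\subsection*{The problems of L\"uroth and Noether}

\begin{cor} \label{cor.luroth}
Let $k \subset E \subset k(x_1,\dots,x_m)$ be a field of transcendence degree
$n$ over $k$, where $x_1,\dots,x_m$ are independent variables. Then there are
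$t_1,\dots,t_n \in E$ such that $[E:k(t_1,\dots,t_n)] \leq N(n)$.
\end{cor}

\begin{proof}
By \S\ref{ss.var} and \S\ref{ss.rc}(ii), $E$ is the function field of a
rationally connected $k$-variety. Now apply Theorem~\ref{thm.main}.
\end{proof}

\begin{example}
Let $G$ be a finite group of $k$-automorphisms of $k(x_1,\dots,x_n)$. The
field of invariants need not be purely transcendental, even if $k=\bbC$ and
$G$ acts linearly~\cite{saltman}. By Corollary~\ref{cor.luroth}, it has
degree at most $N(n)$ over a purely transcendental subfield, whatever the
order of $G$.
\end{example}

\section{Abelian subgroups as obstructions to points of small degree}
\label{sect8}

In this section we assume that $k$ is algebraically closed. We will construct
rationally connected varieties without points of small degree over function
fields $K/k$.

\subsection*{Twisted varieties}

Let $G$ be a finite group acting on a projective $k$-variety $X$. Choose a
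faithful linear representation $W$ of $G$ and set $K=k(W)^G$. The quotient
$X^\tau$ of $X \times_k \Spec k(W)$ by the diagonal action of $G$ is a
$K$-variety which becomes isomorphic to $X$ over $k(W)$; see~\cite{dr}. In
particular, if $X$ is rationally connected then so is $X^\tau$.

We shall use the following ``going down'' theorem of Reichstein and
Youssin~\cite[Proposition 5.3]{ry}, in the form proved by Koll\'ar and
Szab\'o~\cite[Proposition A.2]{ry}. {\em Let $A$ be a finite abelian group
and let $Y \dra Z$ be an $A$-equivariant rational map of $k$-varieties, with
$Z$ complete. If $A$ fixes a smooth point of $Y$ then $A$ fixes a point of
$Z$.}

\begin{lem} \label{lem.orbits}
Suppose $X^\tau$ has a closed point of degree $d$, and let $A$ be an abelian
subgroup of $G$. Then $d$ is a sum of lengths of (not necessarily distinct)
$A$-orbits in $X(k)$.
\end{lem}

\begin{proof}
The preimage of the closed point in $X \times_k \Spec k(W)$ is an effective
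zero-cycle of degree $d$, invariant under the diagonal action of $G$. It
defines a $G$-equivariant rational map $W \dra \Sym^d(X)$. The origin is a
smooth point of $W$ fixed by $A$, and $\Sym^d(X)$ is projective. Hence $A$
fixes a point of $\Sym^d(X)$. This point is an $A$-invariant effective
zero-cycle of degree $d$ on $X$, that is, a sum of $A$-orbits.
\end{proof}

\begin{remark}
Take $G=A$ in Lemma~\ref{lem.orbits} and apply Corollary~\ref{cor.points} to
$X^\tau$. We see that a finite abelian group acting on a projective
rationally connected $n$-fold has an orbit of length $\leq N(n)$. Without the
explicit constant, this is known for all finite groups by~\cite{ps}
and~\cite{birkar}. For $p$-groups, better bounds come from Chern numbers;
see~\cite{kz}.
\end{remark}

\subsection*{The del Pezzo surface of degree six}

Let $S \subset \bbP^2 \times \bbP^2$ be the smooth rational surface
\[ x_1y_1=x_2y_2=x_3y_3 \, . \]
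The diagonal torus $T$ of $\operatorname{PGL}_3$ acts on $S$ by
$t(x,y)=(tx,t^{-1}y)$. Let $\rho$ be the automorphism of $S$ which permutes
the three indices cyclically, and let $\theta(x,y)=(y,x)$. Both normalize
$T$, and they commute with each other. Thus $\rho$, $\theta$ and the
$6$-torsion subgroup of $T$ generate a finite group $H$.

Forms of $S$ all of whose closed points have degree divisible by $6$ are well
known; see, e.g.,~\cite{ab}. The following lemma will allow us to take
products.

\begin{lem} \label{lem.dp6}
For $p=2$ and for $p=3$, the group $H$ has an abelian $p$-subgroup $A_p$ with
no fixed points in $S$.
\end{lem}

\begin{proof}
Let $\omega$ be a primitive cube root of unity and let $A_3$ be generated by
$\rho$ and $u=\diag(1,\omega,\omega^2)$. These are commuting elements of
order $3$. The first projection $S \to \bbP^2$ is $A_3$-equivariant. The
fixed points of $u$ in $\bbP^2$ are the three coordinate points, and $\rho$
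fixes none of them. Hence $A_3$ has no fixed points in $S$.

Let $A_2$ be generated by $\theta$ and $v=\diag(1,1,-1)$. Since
$\theta v \theta=v^{-1}=v$, these are commuting involutions. The fixed points
of $\theta$ in $S$ are the four points $(x,x)$ with $x=(1:\pm 1:\pm 1)$, and
$v$ fixes none of them.
\end{proof}

\begin{thm} \label{thm.growth}
For every $n \geq 1$,
\[ 6^{[n/2]} \leq \delta(n) \leq \iota(n) \leq (n(n+1))^n \, . \]
\end{thm}

\begin{proof}
The last inequality is Theorem~\ref{thm.main}, and the middle one follows
from Corollary~\ref{cor.points}. To prove the first, set $m=[n/2]$ and let
$G=H^m$ act on $X=S^m \times \bbP^{n-2m}$, factor by factor on $S^m$ and
trivially on $\bbP^{n-2m}$. Then $X^\tau$ is a smooth projective rationally
connected $K$-variety of dimension $n$.

Let $p=2$ or $3$. By Lemma~\ref{lem.dp6}, the length of every $A_p$-orbit in
$S$ is divisible by $p$. An orbit of the abelian subgroup
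$(A_p)^m \subset G$ in $X$ is a product of $m$ such orbits and a point, so
its length is divisible by $p^m$. By Lemma~\ref{lem.orbits}, the degree of
every closed point of $X^\tau$ is divisible by both $2^m$ and $3^m$. Thus
$\delta(n) \geq 6^m$.
\end{proof}

\end{document}
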